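# Interpolation for space curves of arbitrary genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** If the normal bundle of a smooth space curve satisfies interpolation, then it has no $H^1$. We prove that, apart from exactly nine pairs $(d,g)$, this is the only obstruction to the existence of an interpolating curve of degree $d$ and genus $g$. We make no Brill–Noether hypothesis.

## 1. Introduction

We work over $\mathbb C$. A *curve* is a smooth connected curve $C\subset\mathbb P^3$, of degree $d$ and genus $g$, unless stated otherwise. Its normal bundle $N=N_C$ has $\chi(N)=4d$. We say that $C$ *satisfies interpolation* if $H^0(N(-D))=H^1(N(-D))=0$ for a general effective divisor $D$ of degree $2d$. Equivalently, $H^1(N)=0$ and deformations of $C$ pass through $2d$ general points.

### Previous results

Atanasov [A] proved interpolation for a general curve with $g\le d-3$, except for $(d,g)=(5,2)$. Vogt [V], using work of Larson [L], extended this to general Brill–Noether curves, which exist for $g\le (4d-12)/3$. There is one further exception, $(6,4)$. The analogous theorems in $\mathbb P^r$ are due to Atanasov–Larson–Yang [ALY] and Larson–Vogt [LV].

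Beyond the Brill–Noether range, Ellingsrud and Hirschowitz [EH] obtained curves with $H^0(N(-2))=0$, a condition that implies interpolation, for genera up to the order $d^{3/2}$. Perrin [P] used this condition and liaison to treat many pairs $(d,g)$. To my knowledge, no result covering all degrees and genera was known.

### New results

**Theorem 1.** *There is a curve of degree $d$ and genus $g$ satisfying interpolation if and only if there is one with $H^1(N)=0$ and $(d,g)$ is not among*
$$(2,0),\ (3,1);\qquad (5,2),\ (6,4),\ (7,6),\ (8,8);\qquad (10,12),\ (11,15),\ (12,18).$$
*Each of these nine pairs is realized by a curve with $H^1(N)=0$.*

Put
$$G_n(d)=nd+1-\binom{n+3}{3},\qquad G(d)=\max_{n\ge0}G_n(d)=\tfrac{2\sqrt2}{3}d^{3/2}-2d+O(\sqrt d).$$

**Theorem 2.** *For every $d\ge1$ and $0\le g\le G(d)$ with $(d,g)\neq(2,0),(5,2)$, there is a curve of degree $d$ and genus $g$ satisfying interpolation.*

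A *regular component* is an irreducible component of the open subset of the Hilbert scheme that parametrizes curves with $H^1(N)=0$. It is smooth of dimension $4d$.

**Theorem 3.** *The general curve in a regular component satisfies interpolation in each of the following cases:*

*(a) $H^1(N(-1))=0$, that is, its plane section is a general set of points, and $(d,g)\ne(2,0),(5,2)$;*

*(b) $g\ge\frac{15}{16}d^{3/2}$.*

By [A, §3], the curves in these theorems have semistable normal bundle and satisfy strong interpolation. In particular, their deformations pass through $a$ general points and meet $b$ general lines whenever $2a+b\le 4d$.

Every curve with $H^1(N)=0$ has $g<\frac{2\sqrt2}{3}d^{3/2}$, by (3) below. So only a strip of width $O(d)$ lies beyond Theorem 2. We do not list the pairs in this strip for which a curve with $H^1(N)=0$ exists, but Theorem 1 applies to all of them.

The condition $H^0(N(-2))=0$ cannot give Theorems 1 and 2. By (1) and (2) below, it fails whenever $g>G(d)$. It also fails when $g=G(d)$, unless $d$ is a triangular number.

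The idea of the proof is that a failure of interpolation makes the curve move in a very large family on a surface. The theory of surfaces then restricts this severely. The first step, Lemma 4, is in the spirit of Perrin's notion of $h^0$-stability [P].

## 2. Preliminaries

Since $\det N=K_C(4)$, Serre duality gives
$$H^1(N(-i))^\vee=H^0(N(i-4)).\tag{1}$$
Let $s=s(C)$ be the least degree of a surface containing $C$. The partial derivatives of its equation do not all vanish on $C$, so they define a nonzero map $N\to\mathcal O_C(s)$. Hence
$$H^1(N(-i))=0\ \Longrightarrow\ H^1(\mathcal O_C(s-i))=0.\tag{2}$$
We have $h^0(\mathcal O_C(s))>h^0(\mathcal O_C(s-1))\ge\binom{s+2}3$. Thus $H^1(N)=0$ implies
$$g<sd-s^3/6.\tag{3}$$

Besides Clifford's theorem, the Hodge index theorem and Kawamata–Viehweg vanishing, we use the following results.

* **Martens' bound** [ACGH, Ch. IV]. Let $B$ be a smooth projective curve of genus $\pi$, and let $L$ be general in an irreducible $w$-dimensional subvariety of $\operatorname{Pic}B$. If $h^0(L),h^1(L)>0$, then $w\le\pi+1-h^0(L)-h^1(L)$. Indeed, the tangent space annihilates the image of the Petri map, which has dimension at least $h^0(L)+h^1(L)-1$.
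* **Uniform position** [ACGH, Ch. III]. The monodromy group of a general plane section of a curve is the full symmetric group.
* **Fulton–Hansen** [FH]. An unramified morphism from an irreducible projective surface to $\mathbb P^3$ is a closed embedding.
* **Xiao's inequality** ([X]; see also [Se] for the isotrivial case). If a smooth projective surface that is not birationally ruled is fibred over $\mathbb P^1$ in curves of genus $\pi\geq 2$, then its irregularity is at most $(\pi+1)/2$.
* **Gruson–Peskine** [GP], in a special case. If $n\ge a>b\ge1$, then $(1,2,\dots,n,a,b)$ is the $h$-vector of a smooth connected arithmetically Cohen–Macaulay space curve.

## 3. The surface forced by a failure of interpolation

Throughout this section, $\mathcal H$ is a regular component whose general curve $C$ does not satisfy interpolation.

**Lemma 4.** *There are an irreducible family $\mathcal S$ of integral surfaces in $\mathbb P^3$ and a dominant rational map $\varphi:\mathcal H\dashrightarrow\mathcal S$ such that $C\subset\varphi(C)$ and $\dim\mathcal S\le 2d-1$.*

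*Proof.* Let $\mathcal H_j$ be the irreducible variety of tuples $(C,p_1,\dots,p_j)$ with distinct $p_i\in C$, and let $\mathrm{ev}_j:\mathcal H_j\to(\mathbb P^3)^j$ be the evaluation map. Its differential has kernel $H^0(N(-\sum p_i))$ and cokernel $H^1(N(-\sum p_i))$. Let $m$ be the largest $j$ for which $\mathrm{ev}_j$ is dominant. By generic smoothness, $m<2d$.

A component of a general fibre of $\mathrm{ev}_m$ has dimension $4d-2m\ge2$. Its curves do not fill $\mathbb P^3$, because $\mathrm{ev}_{m+1}$ is not dominant. So they sweep out an integral surface. This defines a rational map $\Phi$ from $\mathcal H_m$ to a space of surfaces, constant on the components of general fibres of $\mathrm{ev}_m$. It also shows that the image of $\mathrm{ev}_{m+1}$ has dimension $3m+2$. Hence the general fibre of $\mathrm{ev}_{m+1}$ has dimension $4d-2m-1\ge1$.

Take a general point $(C,p_0,\dots,p_m)\in\mathcal H_{m+1}$, and put $D=\sum p_j$ and $D_i=D-p_i$. The curves in the component of the fibre of $\mathrm{ev}_{m+1}$ through this point sweep out a surface. It is contained in every $\Phi(C,D_i)$, so all these surfaces coincide. Thus $\Phi$ is independent of each marked point, and it descends to a rational map $\varphi$ on $\mathcal H$. Let $\mathcal S$ be its image.

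The kernel of $d\varphi$ at $C$ contains every $H^0(N(-D_i))$. This space is spanned by $H^0(N(-D))$ and one further section, which is nonzero at $p_i$ and zero at the other $p_j$. So the kernel has dimension at least $(4d-2m-1)+(m+1)=4d-m$. Therefore $\dim\mathcal S\le m$. ∎

Let $S=\varphi(C)$, of degree $\sigma\ge s$. Let $\nu:X\to S$ be the minimal resolution of its normalization. Write $K$, $q$, $p_g$ for the canonical class, irregularity and geometric genus of $X$, and $H$ for the pullback of a plane. Let $B\subset X$ be the preimage of a general plane. It is smooth and connected, say of genus $\pi$. Put
$$A=K+4H,\qquad \alpha=A\cdot H=3\sigma+2\pi-2.$$
Since $H$ is nef and big, we have $H^1(X,-H)=0$ and
$$h^0(A)=\chi(A)=2\alpha+1-q+p_g.\tag{4}$$

The component through $C$ of the fibre of $\varphi$ has dimension
$$\ell=4d-\dim\mathcal S\ge 2d+1,$$
and $C$ is general in it. In particular $C\not\subset\operatorname{Sing}S$. So $C$ lifts isomorphically to $X$, where it moves in an $\ell$-dimensional family. The line bundle $M=N_{C/X}$ is a subsheaf of $N$ with $h^0(M)\ge\ell$. By (1) and restriction to $C$,
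$$H^0(X,C-4H)=0,\qquad\text{and}\qquad H^0(X,C-3H)=0\ \text{ if }H^1(N(-1))=0.\tag{5}$$

Let $w\le q$ be the dimension of the image of this family in $\operatorname{Pic}X$. Put
$$L_i=\mathcal O_B(C-iH),\qquad h_i=h^0(L_i),$$
so that $\deg L_i=d-i\sigma$. Since $H^1(\mathcal O_X)\to H^1(\mathcal O_B)$ is injective, each $L_i$ is general in a $w$-dimensional subvariety of $\operatorname{Pic}B$. Successive restriction to $B$, and the equality $\dim\operatorname{Sym}^dB=d$, give
$$\ell\le h^0(X,C)-1+w\le h_0+h_1+h_2+h_3-1+w,\qquad h_0-1+w\le d.\tag{6}$$

**Lemma 5.** *The bundles $L_0,\dots,L_3$ are nonspecial. Consequently*
$$2\alpha+1-q\le\dim\mathcal S\le 2d-1.\tag{7}$$

*Proof.* It suffices to treat $L_3$. Suppose it is special. Then $d-3\sigma\le2\pi-2$, that is, $d\le\alpha$. Note that $h_{i+1}<h_i$ whenever $h_i>0$.

First, $h_1+h_2\le d$:

* If $L_2$ is nonspecial, so is $L_1$, and $h_1+h_2=2d-\alpha\le d$.
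* If $L_2$ is special and $L_1$ is not, then $h_2\le\pi$ and $h_1=d-\sigma+1-\pi$.
* If $L_1$ is special, then either $h_1=h_2=0$, or Clifford's theorem gives $h_1+h_2\le 2h_1-1\le d-\sigma+1$.

Second, $h_0+h_3+w\le d+1$:

* If $h_3=0$, this is part of (6).
* If $L_0$ is special, Martens' bound gives $w\le d+2-2h_0$, and $h_3\le h_0-1$.
* If $L_0$ is nonspecial and $h_3>0$, then $h_0=d+1-\pi$, and Martens' bound for $L_3$ gives $w\le\pi-h_3$.

Now (6) gives $\ell\le2d$, a contradiction.

Thus $h_i=d-i\sigma+1-\pi$ for $0\le i\le3$. Then (6) gives $\ell\le4d-2\alpha-1+q$, which proves (7). ∎

We next turn deformations of $S$ into sections of $A$. After an étale base change near the general point $S\in\mathcal S$, the maps $\nu$ fit into a family with smooth sources. Let $F$ be the equation of $S$, and represent a tangent vector to $\mathcal S$ by a form $\dot F$ modulo $F$. Locally on $X$, it gives a velocity field $\dot\nu\in\nu^*T_{\mathbb P^3}$, well defined modulo $d\nu(T_X)$.

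Contract a nowhere vanishing section of $K_{\mathbb P^3}(4)$ with $\dot\nu$, and pull back to $X$. This defines a linear map
$$\theta:T_S\mathcal S\to H^0(X,A).$$
In affine coordinates,
$$\theta(\dot F)=\dot x\,dy\wedge dz+\dot y\,dz\wedge dx+\dot z\,dx\wedge dy.\tag{8}$$
Differentiating $F\circ\nu=0$ gives $\nu^*\dot F=-dF(\dot\nu)$. So, over the smooth locus of $S$, the section $\theta(\dot F)$ vanishes exactly where $\dot F$ does. In particular $\theta$ is injective.

**Lemma 6.** *If $p_g=0$, then $S$ is smooth, $\sigma\le3$, and $d>\sigma^2$.*

*Proof.* By (4) and (7), $\theta$ is surjective.

Suppose that $\nu$ contracts a curve to a point $P$. Let $Z=\sum m_EE\neq0$ be the fixed part of the pullback of the system of planes through $P$. Affine coordinates centred at $P$ vanish to order at least $m_E$ along $E$. So the form (8) vanishes there to order at least $2m_E-1\ge m_E$. Hence $h^0(A-Z)=h^0(A)$.

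On the other hand, $H-Z$ moves without fixed components, so $4H-Z$ is nef and big. Vanishing and Riemann–Roch give
$$h^0(A-Z)=h^0(A)+\tfrac12(Z^2-K\cdot Z).$$
Here $Z^2<0$, and $K\cdot Z\ge0$ because the resolution is minimal. This is a contradiction.

So $\nu$ is finite, and $H$ is ample and globally generated. By Kodaira vanishing and Castelnuovo–Mumford regularity, $A$ is globally generated. The forms (8) vanish wherever $d\nu$ drops rank, so $\nu$ is unramified. By Fulton–Hansen, $S$ is smooth. Since $p_g=0$, we get $\sigma\le3$. Finally $q=0$ and $\alpha=\sigma^2$, so (7) gives $d>\sigma^2$. ∎

**Lemma 7.** *Put $\delta=\deg N=4d+2g-2$. If $p_g>0$, then $\sigma\ge4$ and*
$$4\sigma\le\alpha\le\frac{8d-3\sigma-4}{7},\tag{9}$$
$$\sigma(4\delta+7\alpha-12\sigma)-(2d+\alpha)^2\le0.\tag{10}$$
*If $\sigma=4$, then $d\ge17$. Moreover, (10) remains true when $\alpha$ is replaced by any larger real number.*

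*Proof.* Since $K$ is effective, $\alpha-4\sigma=K\cdot H\ge0$. Also $\pi\le\binom{\sigma-1}2$ gives $\alpha\le\sigma^2$. Hence $\sigma\ge4$ and $\pi\ge3$.

Apply Xiao's inequality to a general pencil of plane sections, after blowing up its base points. It gives $q\le(\alpha-3\sigma+4)/4$. Together with (7), this proves (9).

Let $X\to X_0$ be the map to the minimal model, a composite of $r$ blow-ups. Write $K=K_0+E_1+\dots+E_r$, where $K_0$ is the nef pullback of $K_{X_0}$ and the $E_i$ are the total exceptional divisors. Each $E_i$ contains a $(-1)$-curve, and $\nu$ contracts no such curve. So $K\cdot H\ge r$, and $K^2=K_0^2-r\ge-K\cdot H$. Consequently
$$A^2\ge7K\cdot H+16\sigma=7\alpha-12\sigma.$$
By adjunction $C\cdot(C+A)=\delta$, so $(2C+A)^2=4\delta+A^2$. The Hodge index theorem for $2C+A$ and $H$ now gives (10). The left side of (10) is decreasing in $\alpha$ for $\alpha\ge4\sigma$.

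If $\sigma=4$, then $\alpha=16$ and $K\cdot H=0$. So $r=0$, and the Hodge index theorem shows that $K$ is numerically trivial. As $p_g>0$, the surface is K3 or abelian. An abelian surface would have $h^0(H)=2$, which is impossible. Hence $q=0$, and (7) gives $d\ge17$. ∎

### Proof of Theorem 3

Suppose that interpolation fails, and keep the notation above.

(a) By (5), the term $h_3$ can be omitted from (6). Hence
$$2d+1\le d+h_1+h_2=3d-\alpha,\qquad\text{that is,}\qquad d\ge3\sigma+2\pi-1.$$

The $d$ points of $\Gamma=C\cap B$ are smooth points of $S$. The map $H^0(N)\to N|_\Gamma$ is surjective by hypothesis. For $v\in H^0(N)$, the form $\dot F=d\varphi(v)$ satisfies $\dot F|_C=-dF(v)$. So the forms $\dot F$ take arbitrary values on $\Gamma$, and hence so do the sections $\theta(\dot F)$. Therefore
$$d\le h^0(A|_B)=h^0(K_B(3))=3\sigma+\pi-1.$$

It follows that $\pi=0$ and $d=3\sigma-1$. Then $K\cdot H<0$, so $p_g=0$. By Lemma 6, $S$ is a plane or a smooth quadric. In the first case $(d,g)=(2,0)$. In the second, $C$ is a quintic moving in dimension at least $11$ on the quadric. So it has type $(2,3)$, and $(d,g)=(5,2)$.

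(b) Put $x=s/\sqrt d$. If $x\le1.32$, then (3) gives
$$g<(x-x^3/6)\,d^{3/2}<0.937\,d^{3/2}.$$
If $x>1.32$, then $p_g>0$ by Lemma 6. Now (9) and (10) give $8gs<(22d/7)^2$, so $g<0.936\,d^{3/2}$. Both bounds contradict the hypothesis. ∎

## 4. The range $g\le G(d)$

Call $(d,g)$ *good* if some curve of degree $d$ and genus $g$ has $H^1(N(-1))=0$. Such a curve also has $H^1(N)=0$. By Theorem 3(a), Theorem 2 follows from the next proposition.

**Proposition 8.** *Every pair $(d,g)$ with $d\geq1$ and $0\le g\le G(d)$ is good.*

Constructions of this kind go back to [EH], Fløystad [Fl] and an unpublished preprint of Walter [W]. We claim no priority for Proposition 8, but we include a proof.

**Lemma 9.** *Let $(d',g')$ be good, let $k\ge1$, and suppose that*
$$\max\Big\{1,\binom{k-1}2\Big\}\le\gamma\le\min\Big\{d',\binom{k+1}2\Big\}.$$
*Then $\big(d'+k,\ g'+\binom{k-1}2+\gamma-1\big)$ is good.*

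*Proof.* Choose a curve $C'$ of degree $d'$ and genus $g'$ with $H^1(N_{C'}(-1))=0$. After deforming it, we may assume that it meets a plane $\Pi$ in $d'$ general points. Choose a smooth curve $Y\subset\Pi$ of degree $k$ through a subset $\Gamma$ of $\gamma$ of these points, avoiding the others. The union $W=C'\cup Y$ is connected and nodal, with the required degree and arithmetic genus.

We claim that $N_W$ has a filtration with subsheaf, middle term and quotient equal, respectively, to
$$\mathcal O_Y(k)(-\Gamma),\qquad N_{C'},\qquad\mathcal O_Y(1)(\Gamma).$$
Away from the nodes, this comes from the normal bundle sequence of $Y\subset\Pi\subset\mathbb P^3$.

At a node, take local coordinates with $\Pi=\{z=0\}$, $Y=\{y=z=0\}$ and $C'=\{x=y=0\}$. A section of $N_W$ is a pair $(a,b)$ of functions on $W$, the images of the generators $y$ and $xz$ of the ideal. The quotient map is $(a,b)\mapsto (b/x)|_Y$. Its kernel maps onto $N_{C'}$ by $y\mapsto a|_{C'}$ and $x\mapsto (b/z)|_{C'}$. What remains consists of the pairs with $b=0$ and $a|_{C'}=0$, and this is $N_{Y/\Pi}(-\Gamma)$. This proves the claim.

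All three pieces have $H^1=0$ after twisting by $\mathcal O(-1)$. For the first, $\Gamma$ imposes independent conditions on plane curves of degree $k-1$. For the third, the dual space $H^0(\mathcal O_Y(k-3)(-\Gamma))$ is zero. So $H^1(N_W(-1))=H^1(N_W)=0$, and the Hilbert scheme is smooth at $W$.

Moreover, $H^0(N_W)\to H^0(\mathcal O_Y(1)(\Gamma))$ is surjective, and $\mathcal O_Y(1)(\Gamma)$ is globally generated because it is $0$-regular. A general section of $N_W$ therefore has $b\ne0$ at every node, so it smooths all the nodes. Semicontinuity finishes the proof. ∎

*Proof of Proposition 8.* We use induction on $d$, starting from a line. Lemma 9 with $k=\gamma=1$ covers all $g\le G(d-1)$.

Choose $t$ with $\binom{t+1}2\le d<\binom{t+2}2$. Since $G_n(d)-G_{n-1}(d)=d-\binom{n+2}2$, we have $G(d)=G_{t-1}(d)$. Hence $G(d-1)\ge G(d)-(t-1)$. It remains to treat $g=G(d)-j$ with $0\le j\le t-2$.

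Put $d'=d-t$. Then $\binom t2\le d'\le\binom{t+1}2$, so $G(d')=G_{t-2}(d')$. Apply Lemma 9 to $(d',G(d'))$ with $k=t$ and $\gamma=d'-j\ge\binom{t-1}2+1$. The resulting genus is
$$G_{t-2}(d')+\binom{t-1}2+d'-j-1=G_{t-1}(d)-j.\qquad∎$$

## 5. The range $g>G(d)$

Fix $(d,g)$ with $g>G(d)$. Put
$$c(n)=\chi(\mathcal I_C(n))=g-G_n(d),\qquad\psi(n)=c(n)+c(n-1).$$
Then $c(n)\ge1$ for all $n\ge0$, and
$$c(n)-c(n-1)=\binom{n+2}2-d,\qquad\psi(n)-\psi(n-1)=(n+1)^2-2d.\tag{11}$$
For given $n$, the two numbers $c(n)$ and $c(n-1)$ determine $d$ and $g$.

**Lemma 10.** *Suppose that $\psi(n)\le n$, or that $n\ge5$ and $(c(n),c(n-1))=(n,1)$. Then there is a curve of degree $d$ and genus $g$ with $H^1(N)=0$ and $s=n$.*

*Proof.* The local-to-global spectral sequence gives $H^1(N)=\operatorname{Ext}^2(\mathcal I_C,\mathcal I_C)$. Given a locally free resolution $0\to\mathcal E\to\mathcal G\to\mathcal I_C(n)\to0$, this group vanishes provided that
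$$H^1(\mathcal E^\vee\otimes\mathcal G)=H^2(\mathcal End\,\mathcal E)=H^2(\mathcal End\,\mathcal G)=H^3(\mathcal G^\vee\otimes\mathcal E)=0.\tag{12}$$

In the first case, put $a=n+1-c(n)$ and $b=c(n-1)$, so that $n\ge a>b\ge1$. Take the Gruson–Peskine curve with $h$-vector $(1,\dots,n,a,b)$. It has $s=n$, $\chi(\mathcal I_C(n))=n+1-a$ and $\chi(\mathcal I_C(n-1))=b$. In its minimal resolution, $\mathcal E$ and $\mathcal G$ are sums of line bundles $\mathcal O(i)$ with $-3\le i\le0$. So (12) holds.

In the second case, put
$$\mathcal E=\mathcal O(-3)\oplus T_{\mathbb P^3}(-2)\oplus\mathcal O(-1)^{n-5},\qquad\mathcal G=\mathcal O^n.$$
The bundle $\mathcal E$ has rank $n-1$ and degree $-n$, and $\mathcal E^\vee$ is globally generated. By the Bertini theorem for degeneracy loci [K], a general map $\mathcal E\to\mathcal G$ has cokernel $\mathcal I_C(n)$, with $C$ smooth of dimension one. The Euler sequence gives (12). It also gives
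$$H^1(\mathcal I_C)=0,\qquad H^0(\mathcal I_C(n-1))=0,\qquad\chi(\mathcal I_C(n))=n,\qquad\chi(\mathcal I_C(n-1))=1.$$
So $C$ is connected and has the required invariants. ∎

**Proposition 11.** *Suppose that a curve of degree $d$ and genus $g>G(d)$ with $H^1(N)=0$ exists. Among the regular components with these invariants, choose one whose general curve $C$ has the largest $s$. Then $C$ satisfies interpolation, unless $(d,g)$ is one of*
$$(3,1),\ (6,4),\ (7,6),\ (8,8),\ (10,12),\ (11,15),\ (12,18).$$

*Proof.* Suppose that interpolation fails, and use the notation of §3. By semicontinuity, no curve with these invariants and $H^1(N)=0$ has a larger value of $s$. Since $s\le\sigma$, Lemma 10 gives
$$\psi(\sigma+1)\ge\sigma+2,\qquad\psi(\sigma+2)\ge\sigma+3.\tag{13}$$
If $c(\sigma)=1$, then $\psi(\sigma+1)=2+\binom{\sigma+3}2-d$. So (13) and the second case of Lemma 10 show that
$$c(\sigma)=1\ \Longrightarrow\ d\le\binom{\sigma+2}2+2,\quad\text{with strict inequality if }\sigma\ge4.\tag{14}$$
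Also, (2) and the definition of $s$ give
$$h^0(\mathcal I_C(s))\ge c(s),\qquad h^0(K_C(1-s))\ge c(s-1).\tag{15}$$

**Case 1: $p_g=0$.** By Lemma 6, $\sigma\le3$ and $d>\sigma^2$. Bézout's theorem gives $s=\sigma$ and $h^0(\mathcal I_C(\sigma))=1$. Hence $c(\sigma)=1$, that is, $g=G_\sigma(d)+1$. Since $c(\sigma-1)\ge1$, (11) and (14) give
$$\binom{\sigma+2}2\le d\le\binom{\sigma+2}2+2.$$
For $\sigma=1$, the genus formula for plane curves leaves only $(3,1)$. For $\sigma=2,3$ we obtain the other six listed pairs.

**Case 2: $p_g>0$ and $d\le\binom{\sigma+2}2+1$.** Lemma 7 gives $\sigma\ge5$ and $8d\ge31\sigma+4$, so $d\ge20$. Substituting the upper bound (9) into (10) gives
$$196\,\delta\le\frac{(22d-4)^2}{\sigma}-524d+744\sigma+220.$$
The right side is decreasing in $\sigma$ for $0<\sigma\le 8d/31$.

Let $n$ be the integer with $\binom{n+1}2+2\le d\le\binom{n+2}2+1$. Then $5\le n\le\sigma$, so we may replace $\sigma$ by $n$. Using $g\ge G_n(d)+1$, we obtain $R_n(d)\le0$, where
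$$R_n(d)=n\Big[392\Big((n+2)d+1-\tbinom{n+3}3\Big)+524d-744n-220\Big]-(22d-4)^2.$$
This function is concave in $d$. At the two ends of the interval,
$$3R_n\big(\tbinom{n+1}2+2\big)=29n^4+648n^3-3077n^2+4548n-4800,$$
$$3R_n\big(\tbinom{n+2}2+1\big)=29n^4+372n^3-2057n^2-732n-4800.$$
At $n=5$ these equal $40140$ and $4740$. After division by $n^2$, both are increasing for $n\ge5$. So $R_n(d)>0$, a contradiction.

**Case 3: $p_g>0$ and $d\ge\binom{\sigma+2}2+2$.** By (11) and (14), we have $c(s)\ge c(\sigma)\ge2$ and $\psi(s)\ge\psi(\sigma)$. By (15), we can choose a subspace $U\subset H^0(\mathcal I_C(s))$ of dimension $c(s)-1\ge1$ that does not contain the equation $F$ of $S$. Bézout's theorem gives
$$d\le s\sigma\le\sigma^2<2d.$$
In particular $\sigma\ge5$, since $\sigma=4$ would give $17\le d\le16$.

*Step 1: a further inequality.* We claim that
$$\psi(\sigma)\le2d+1-\tfrac32(\alpha+\sigma).\tag{16}$$
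Let $\Gamma=C\cap B$, and define $\tau$ by $h^0(M)-h^0(M(-1))=d-\tau$. Then $\tau<d$, because $h^0(M)>0$. Since $H^1(X,-H)=0$, Lemma 5 gives
$$h^0(M(-1))\le h^0(X,C-H)\le h_1+h_2+h_3=3d-\tfrac32(\alpha+\sigma).$$
As $h^0(M)\ge2d+1$, we get $\tau\le2d-1-\frac32(\alpha+\sigma)$. So it suffices to show that $\tau\ge\psi(s)-2$.

By duality, $\tau$ is the rank of the restriction of $H^0(K_C\otimes M^{-1}(1))$ to $\Gamma$. Each $u\in U$ defines a section of $\mathcal O_X(sH-C)$, and hence a section $e_u\in H^0(M^{-1}(s))$. Put $T=H^0(K_C(1-s))$. The products $te_u$, for $t\in T$ and $u\in U$, lie in $H^0(K_C\otimes M^{-1}(1))$.

Restriction to $\Gamma$ is injective on $T$, by (2). The map $u\mapsto e_u|_\Gamma$ is also injective. Indeed, if $e_u|_\Gamma=0$, then $u|_B$ vanishes on $2\Gamma$. Since $s\sigma<2d$, this forces $u|_B=0$. So $u$, minus a scalar multiple of $F$ when $s=\sigma$, is divisible by the equation of the plane of $B$. The quotient has degree $s-1$ and vanishes on $C$, so it is zero. By the choice of $U$, we get $u=0$.

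By uniform position, any $\dim T$ points of $\Gamma$ impose independent conditions on $T$. Likewise, any $\dim U$ points impose independent conditions on the sections $e_u$. Choose $\min\{d,\dim T+\dim U-1\}$ points of $\Gamma$. For each of them, some product $te_u$ is nonzero at that point and zero at the other chosen points. Since $\tau<d$, it follows that
$$\tau\ge\dim T+\dim U-1\ge\psi(s)-2.$$
This proves (16).

*Step 2: the numerical contradiction.* From (9), and from (16) combined with (11) and (13), we obtain three upper bounds for $\alpha$:
$$a_0(d)=\frac{8d-3\sigma-4}7,\qquad a_1(d)=\frac{2\sigma^2+3\sigma+6}3,\qquad a_2(d)=\frac{4\sigma^2+15\sigma+22-4d}3.$$
The first inequality of (13) can be rewritten as
$$\delta\ge(2\sigma+5)d-\tfrac16(2\sigma^3+15\sigma^2+31\sigma+18).\tag{17}$$
Define
$$f(x,y)=\sigma\Big[(8\sigma+20)x+7y-\tfrac13(4\sigma^3+30\sigma^2+98\sigma+36)\Big]-(2x+y)^2.$$
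By (17) and Lemma 7,
$$f(d,y)\le0\quad\text{for every }y\ge\alpha.\tag{18}$$

The function $f$ is concave. Also $f(x,a_2(x))$ is increasing for $x\le\sigma^2$, because its derivative is $\sigma(8\sigma+\frac{32}3)-\frac43(2x+a_2(x))$ and $2x+a_2(x)<6\sigma^2$.

The following table evaluates $f$ at four points on the lines $y=a_i(x)$.

| Point | $x$ | On the graph of | Value | Positive for |
|---|---|---|---|---|
| $P_0$ | $\frac{\sigma^2+3\sigma+6}2$ | $a_0$ | $147f=29\sigma^4+372\sigma^3-2333\sigma^2-1164\sigma-11532$ | $\sigma\ge6$ |
| $P_1$ | $\frac{7\sigma^2+15\sigma+27}{12}$ | $a_0,a_1$ | $36f=-\sigma^4+126\sigma^3-675\sigma^2+54\sigma-1521$ | $6\le\sigma\le12$ |
| $P_2$ | $\frac{\sigma^2+6\sigma+8}2$ | $a_1,a_2$ | $9f=-\sigma^4+48\sigma^3-144\sigma^2-522\sigma-900$ | $7\le\sigma\le12$ |
| $P_3$ | $\frac{14\sigma^2+57\sigma+83}{26}$ | $a_0,a_2$ | $507f=56\sigma^4+378\sigma^3-11417\sigma^2-24786\sigma-45387$ | $\sigma\ge13$ |

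To check the last column, note that each polynomial divided by $\sigma^2$ is increasing on the stated range. The values of the polynomials at the start of their ranges are $15432$, $423$, $2453$ and $132804$.

The degree $d$ lies between $\binom{\sigma+2}2+2$, which is the abscissa of $P_0$, and $\sigma^2$.

* If $\sigma\ge13$, then $f$ is positive on the segment $P_0P_3$, and from there along the graph of $a_2$ up to $x=\sigma^2$.
* If $7\le\sigma\le12$, then $f$ is positive on the segments $P_0P_1$ and $P_1P_2$, and from there along the graph of $a_2$ as long as $x\le\sigma^2$.
* If $\sigma=6$, then $a_1=32$ and $f(36,32)=80$. So $f$ is positive on $P_0P_1$ and on the segment from $P_1$ to $(36,32)$.

In each case $f(d,a_i(d))>0$ for some $i$, contradicting (18).

Finally, let $\sigma=5$. Then $23\le d\le25$, and $\alpha\le\lfloor a_1\rfloor=23$. We have $f(24,23)=4$ and $f(25,23)=16$, so (18) forces $d=23$. Now $c(5)\ge2$ gives $g\ge62$, so $\delta\ge214$. With $\alpha$ replaced by $23$, the left side of (10) is at least
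$$5(856+161-60)-69^2=24>0.$$
This contradiction completes the proof. ∎

## 6. Proof of Theorem 1

Suppose that $(d,g)$ is not one of the nine pairs and is realized by a curve with $H^1(N)=0$. An interpolating curve exists by Theorem 2 if $g\le G(d)$, and by Proposition 11 if $g>G(d)$.

Conversely, interpolation implies $H^1(N)=0$. It remains to treat the nine pairs. Put $\sigma=1,2,3$ for the three groups in the list. In every case
$$\sigma d>2g-2,\qquad\sigma d+1-g=\binom{\sigma+3}3-1,\qquad2d\ge\binom{\sigma+3}3.$$
By Riemann–Roch, every curve with these invariants lies on a surface of degree $\sigma$. But $2d$ general points lie on no such surface. So none of these curves satisfies interpolation.

All nine pairs occur on smooth surfaces of degree $\sigma$:

* conics and cubics in a plane;
* curves of type $(3,n)$ on a quadric, for $2\le n\le5$;
* general members of $|3H+R|$ on a cubic surface, where $R$ is a line, a conic or a twisted cubic.

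For these curves, $N$ is an extension of $\mathcal O_C(\sigma)$ by $K_C(4-\sigma)$. Both are nonspecial, so $H^1(N)=0$. ∎

**Remark.** Theorem 1 cannot be strengthened to say that all but finitely many regular components satisfy interpolation. For every $n\ge2$, a curve of type $(3,n)$ on a smooth quadric has $H^1(\mathcal O_C(2))=H^1(N)=0$ and $h^0(\mathcal O_C(2))=9$. Its deformations therefore lie on quadrics and pass through at most nine general points. This is why the component has to be chosen in Proposition 11.
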